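# On the PSPACE-Hardness of Checking Absolute Stability with a Single Nonlinearity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the absolute stability problem: to decide whether a linear plant with one input and one output is stable under every time-varying nonlinearity in a given sector. Equivalently, one asks whether a continuous-time system that switches between two matrices with a rank-one difference is stable. We prove that this problem is PSPACE-hard, even when the matrices differ in a single entry. It is already PSPACE-hard to tell a plant that is unstable in the sector $[0,1]$ from one that is stable in every sector $[0,k]$. We deduce that the switching stability radius of an $n\times n$ interval matrix is PSPACE-hard to approximate within $n^{1-\varepsilon}$. Finally, we show that checking continuous-time switching stability to a prescribed tolerance is PSPACE-complete.

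## I. Introduction

Let $A$ be a real $n\times n$ matrix and let $b,c\in R^n$. The associated Lur'e system is
$$\dot y=Ay-b\,\varphi(t,c^Ty),\qquad \varphi(t,0)=0,\quad 0\le \sigma\varphi(t,\sigma)\le k\sigma^2 .$$
It is *absolutely stable in the sector* $[0,k]$ if its solutions decay exponentially, uniformly over all such $\varphi$. This is the same as uniform exponential stability of
$$\dot y=(A-\kappa(t)\,bc^T)\,y \tag{1}$$
over all measurable gains $\kappa(t)\in[0,k]$. We call the task of deciding this, for rational $A,b,c,k$, the ABSOLUTE-STABILITY problem.

The question goes back to Lur'e and Postnikov [9]. The circle criterion [20] is an efficient sufficient condition. Necessary and sufficient conditions are known in terms of Lyapunov functions of unbounded complexity [11], and variational methods give exact criteria for plants of order two and three (see [15] and the survey [10]). No efficient exact test has been found for general $n$.

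Hardness results have so far needed much richer uncertainty. Gurvits and Olshevsky [8] proved that continuous-time switching stability is NP-hard for $\lceil n^d\rceil$ matrices, for any $d>0$; see also the survey [19]. For their matrices, switching stability coincides with stability of all convex combinations. The latter can be checked in polynomial time when the number of matrices is fixed, so that approach cannot apply to (1). In discrete time, stability of a pair of matrices is NP-hard [18] and boundedness of its products is undecidable [1], but those reductions place no restriction on the rank of the difference. Interval matrices with constant entries are treated in [12], [14]. To our knowledge, ABSOLUTE-STABILITY was not known to be even NP-hard.

Our main result, Theorem 5, is that ABSOLUTE-STABILITY is PSPACE-hard, and that it is just as hard to approximate the largest stable sector within any factor. Theorem 8 gives inapproximability within $n^{1-\varepsilon}$ for interval matrices with time-varying entries. Theorem 9 gives a matching upper bound. Once a tolerance is allowed, switching among any number of matrices can be analyzed in polynomial space, so one uncertain entry is as hard as the general problem.

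The proof uses the gain as a variable damper on a fast oscillator. The damper can hold the oscillator at either extreme or let it swing across, and so it can write any binary signal. A bank of linear filters feeds energy back according to a quadratic function of this signal. The outputs of the filters form a martingale, and we encode an interactive proof in the martingale.

Several ingredients are borrowed. Games against a random opponent come from [13], [17]. Sets with distinct sums were used to prove hardness for circulant graphs in [2]. Reversing an oscillator in half a period is the principle of synchronized switch damping [16]. Amplification of gaps in robustness margins appears, for constant parameters, in [7].

Three limitations should be noted. The nonlinearity may depend on time, and we prove nothing about the class of time-invariant nonlinearities. Our matrices have polynomial bit size, but their time scales are exponentially far apart. Finally, our upper bound applies only to the problem with a tolerance.

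The result accounts for the lack of an exact criterion. Unless NP = PSPACE, absolutely stable plants do not always have certificates of polynomial size that can be checked in polynomial time, whether these are Lyapunov functions, multipliers or anything else. The same holds for plants that are not absolutely stable.

## II. PSPACE-Hardness of Quadratic Optimization over Martingales

This section treats a problem with no dynamics. Let $C_1,\dots,C_J$ be symmetric matrices indexed by a finite set $Y$. The *payoff* of a martingale $X_1,\dots,X_J$ with values in $[-1,1]^Y$ is
$$\mathrm{pay}(X)=\sum_{j=1}^J E\,X_j^TC_jX_j .$$
A *coin martingale* has the form $X_j=E[\xi\mid\epsilon_2,\dots,\epsilon_j]$, where $\epsilon_2,\dots,\epsilon_J$ are independent fair signs and $\xi\in\{-1,1\}^Y$ is a function of them. In particular, $X_1=E\xi$ is deterministic.

An instance of MARTINGALE-PAYOFF with gap $\Delta$ consists of rational matrices $C_j$ and a rational number $\theta_0\ge1$. It is *positive* if some coin martingale has payoff at least $\theta_0$. It is *negative* if every martingale has payoff at most $\theta_0-\Delta$. The task is to tell these cases apart.

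**Theorem 1.** *MARTINGALE-PAYOFF with gap $1/8$ is PSPACE-hard, even when all the $C_j$ are circulant and all numbers in the instance are polynomially bounded.*

We need circulant matrices because a time-invariant plant cannot single out an origin of time. We reach them in three lemmas.

For an integer $m\ge1$, put $q=24m^3+1$ and $\mathbb G=Z_9\times Z_q$. This group is cyclic of order $p=9q$. For an even function $f$ on $\mathbb G$ and $Y\subseteq\mathbb G$, let $f[Y]$ be the matrix $(f(a-b))_{a,b\in Y}$. Put $a_i=3m^3+i+2mi^2$ for $1\le i\le m$, and
$$Y_0=\{0\}\times\{\pm a_1,\dots,\pm a_m\},\qquad Y_1=\{-4,0,4\}\times Z_q .$$

**Lemma 2.** *MARTINGALE-PAYOFF with gap $1/4$ is PSPACE-hard for polynomially bounded instances of the form $C_j=f_j[Y_0]$.*

*Proof.* **1.** Consider a formula whose variables $\xi_1,\dots,\xi_m\in\{-1,1\}$ are set in order. Those with index in a set $\mathcal R$ are set by fair coins, and the others by a player who sees all earlier values. The *value* is the largest probability with which the player can satisfy the formula.

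By Shamir's theorem [17], every language in PSPACE has a public-coin interactive proof with perfect completeness and error at most $1/2$. Write the verifier's circuit as a 3-CNF formula whose gate variables are set last, by the player. This shows that it is PSPACE-hard to distinguish value $1$ from value at most $1/2$.

We may assume that $\xi_1$ belongs to the player and that each clause requires three literals to be not all equal (NAE). To see this, add a new first variable $\xi_1$ standing for "false". Replace $l_1\vee l_2\vee l_3$ by $\mathrm{NAE}(l_1,l_2,w)$ and $\mathrm{NAE}(-w,l_3,\xi_1)$, where $w$ is a new variable that the player sets at the end. Negating all variables preserves both the new clauses and the law of the coins, so the value is unchanged.

**2.** Suppose there are $c$ clauses, and define
$$\chi(x)=\frac18\sum_{\text{clauses}}\big((l_1(x)+l_2(x)+l_3(x))^2-1\big).$$
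At a vertex of the cube, $\chi$ counts the violated clauses. On the cube, $|\chi(x)-\chi(x')|\le3c\|x-x'\|_1$.

Let $B=3c+m$. For a martingale $X_1,\dots,X_m$ in $[-1,1]^m$, set
$$e_i=1-EX_i(i)^2,\qquad b_i=EX_{i-1}(i)^2\quad(i\in\mathcal R),$$
$$U=-B\sum_i e_i-B\sum_{i\in\mathcal R}b_i-E\chi(X_m)-(B+2c)\big(m-E\|X_m\|^2\big).$$
Then $U=\mathrm{pay}(X)-\theta_0$ for suitable matrices $C_j$, with $\theta_0=(2B+2c)m-c/8$. If the value is $1$, a winning strategy gives a coin martingale with $U=0$.

**3.** Suppose the value is at most $1/2$. Given a martingale, let $\xi_i$ be the sign of $X_i(i)$, with either choice at zero. Then
$$E|X_m(i)-\xi_i|=E\big(1-\xi_iX_m(i)\big)=1-E|X_i(i)|\le e_i .$$
For $i\in\mathcal R$, it follows that
$$E\big|E[\xi_i\mid X_1,\dots,X_{i-1}]\big|\le e_i+\sqrt{b_i}.$$

Let $V_i\in[0,1]$ be the value of the game after the moves $\xi_1,\dots,\xi_i$. For $i\notin\mathcal R$ we have $V_i\le V_{i-1}$. For $i\in\mathcal R$, the difference $V_i-V_{i-1}$ is $\xi_i$ times a function of the earlier moves that is bounded by $1/2$. Hence
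$$E\chi(\xi)\ge1-EV_m\ge\frac12-\frac12\sum_{i\in\mathcal R}\big(e_i+\sqrt{b_i}\big),$$
and therefore
$$U\le-\frac12+\Big(3c+\frac12-B\Big)\sum_ie_i+\sum_{i\in\mathcal R}\Big(\frac{\sqrt{b_i}}2-Bb_i\Big)\le-\frac12+\frac m{16B}\le-\frac14 .$$

**4.** It remains to move the instance to $Y_0$. The sum $a_i+a_l$ determines $i+l$ and $i^2+l^2$, and hence $\{i,l\}$. These sums lie in $(6m^3,12m^3]$, while $|a_i-a_l|<3m^3$. We may therefore define
$$f_j\big(0,\pm(a_i+a_l)\big)=\tfrac12C_j(i,l),$$
and $f_j=0$ elsewhere. If $x$ has coordinates $\sigma(i)$ at $a_i$ and $\sigma'(i)$ at $-a_i$, then $x^Tf_j[Y_0]x=\sigma^TC_j\sigma'$.

The payoff of Step 2 is nonnegative for every bounded martingale, inside the cube or not. Indeed, $\sum b_i\le E\|X_m\|^2$, and the quadratic part of $\chi$ is at most $2c\|x\|^2$. Applying this to $\sigma-\sigma'$ gives
$$\sum_jE\,\sigma_j^TC_j\sigma'_j\le\tfrac12\big(\mathrm{pay}(\sigma)+\mathrm{pay}(\sigma')\big),$$
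with equality when $\sigma=\sigma'$. So positive and negative instances are preserved. ∎

To enlarge the index set we freeze the new coordinates. Let $Y\subseteq Z\subseteq\mathbb G$. A *mask* for $(Y,Z)$ is a nonempty set $\mathcal T\subseteq\{-1,0,1\}^Z$ with two properties:

- The zero set of each $\tau\in\mathcal T$ is a translate of $Y$.
- Given $\delta\in(0,1)$, one can compute in polynomial time an even function $w$ and a number $W\ge0$, both bounded by a polynomial in $q$ and $1/\delta$, such that $\tau^Tw[Z]\tau=W$ on $\mathcal T$ and
$$x^Tw[Z]x\le W+\delta-\mathrm{dist}(x,\mathcal T)^2\quad\text{for all }x\in[-1,1]^Z. \tag{2}$$

**Lemma 3.** *If $(Y,Z)$ has a mask, there is a polynomial-time reduction from instances $f_j[Y]$ with gap $\Delta$ to instances $f_j[Z]$ with gap $\Delta-1/16$. It preserves polynomial bounds.*

*Proof.* Write $C_j=f_j[Z]$. Take a polynomially bounded positive integer $L\ge5p\sum_j\|C_j\|$, and put $K=32^3L^4$ and $\delta=1/(32K)$. Add an initial step $X_0$ with $f_0=Kw-\sum_jf_j$, and raise $\theta_0$ by $KW$. By the martingale property, the new payoff is
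$$K\,EX_0^Tw[Z]X_0+\sum_{j\ge1}E(X_j-X_0)^TC_j(X_j-X_0). \tag{3}$$

Given a coin martingale $\sigma$ on $Y$, place it on the zero set of some $\tau\in\mathcal T$. Let $X_0=\tau$ and $X_j=\tau+\epsilon\sigma_j$, where $\epsilon$ is a new fair sign. This is a coin martingale with payoff $KW+\mathrm{pay}(\sigma)$.

Conversely, take any martingale on $Z$ and condition on $X_0=x$. Let $\tau\in\mathcal T$ be nearest to $x$, at distance $d$. Let $\sigma_j$ equal $X_j$ on the zero set of $\tau$ and vanish elsewhere. The mean square of coordinate $a$ of $X_j-x-\sigma_j$ is $x_a^2$ if $\tau_a=0$, and at most $1-x_a^2$ otherwise. Thus
$$E\|X_j-x-\sigma_j\|^2\le2\|x-\tau\|_1\le2\sqrt p\,d .$$
Also $\|X_j-x+\sigma_j\|\le3\sqrt p$. So the sum in (3) differs from $\mathrm{pay}(\sigma)$ by at most $L\sqrt d$, and $L\sqrt d\le1/32+Kd^2$. By (2), the new payoff is at most $KW+\mathrm{pay}(\sigma)+1/16$. ∎

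**Lemma 4.** *The pairs $(Y_0,Y_1)$ and $(Y_1,\mathbb G)$ have masks.*

*Proof.* **1.** Let $G$ be a quadratic form with $G(x)\ge\mu\|x\|^2$, where $\mu>0$. Consider a polytope of diameter $d$. Suppose $G=G^*$ on a nonempty set $\mathcal V$ of its vertices, and $G\le G^*-1$ at the others. If $x=\sum\lambda_vv$ is a convex combination of vertices, then $G(x)=\sum\lambda_v(G(v)-G(v-x))$. Hence
$$G(x)\le G^*-\min(\mu,d^{-2})\,\mathrm{dist}(x,\mathcal V)^2. \tag{4}$$

**2.** For $(Y_0,Y_1)$, let $S$ be the cyclic shift on $R^q$. Put $D=(S+S^{-1})/2$, $V=2I-D^2\succeq I$ and $\Lambda=q^3+1$. Let $H$ be the symmetric circulant matrix with $H_{ab}=0$ if $a-b\in\{\pm a_i\}$ and $H_{ab}=1$ otherwise. For $x=(x_-,x_0,x_+)\in[-1,1]^{Y_1}$, consider
$$\Omega(x)=\Lambda\,x_-^TVx_++x_0^THD(x_-+x_+)-\|x\|^2 .$$
The residues $0,\pm4,\pm8$ are distinct modulo $9$, so this form comes from an even function on $\mathbb G$. With $u=(x_++x_-)/2$ and $u'=(x_+-x_-)/2$,
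$$\Omega(x)=G(u)-\Lambda u'^TVu'-2\|u'\|^2-\|x_0-HDu\|^2,$$
where
$$G(u)=\Lambda u^TVu+\|HDu\|^2-2\|u\|^2\ge\|u\|^2.$$

For $v\in\{-1,1\}^q$, the vector $Dv$ has entries in $\{-1,0,1\}$, and it is nonzero because $q$ is odd. Let $\mathcal V$ consist of those $v$ for which $Dv$ has exactly one nonzero entry. Alternating the signs along $0,2,4,\dots$ gives such a $v$. On $\mathcal V$, the form $G$ equals $G^*=\Lambda(2q-1)-q-2m$. At the other vertices it is at most $\Lambda(2q-2)+q^3-2q\le G^*-1$.

Let $\mathcal T=\{(v,HDv,v):v\in\mathcal V\}$. Its elements have entries in $\{-1,0,1\}$ and vanish exactly on translates of $Y_0$, and $\Omega=G^*$ on $\mathcal T$. If $v\in\mathcal V$ is nearest to $u$, then (4) gives $G(u)\le G^*-\|u-v\|^2/(4q)$. Moreover,
$$\mathrm{dist}(x,\mathcal T)^2\le(2+2q^2)\|u-v\|^2+2\|u'\|^2+2\|x_0-HDu\|^2 .$$
So $16q^3\Omega$ satisfies (2), even with $\delta=0$.

**3.** For $(Y_1,\mathbb G)$, let $M\in[-1,1]^{Z_9}$ be the vector of averages of $x$ over the sets $\{i\}\times Z_q$. Put
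$$t_i=M_i+M_{i+3}+M_{i+6}\quad(i=0,1,2),\qquad G(M)=\tfrac12\sum_{i\in Z_9}(M_i+M_{i+1})^2 .$$
The form $G$ is positive definite because $9$ is odd.

The section $t=0$ of the cube is a product of three hexagons. At its vertices, each triple $(M_i,M_{i+3},M_{i+6})$ is a permutation of $(1,-1,0)$. There $G=6+\sum M_iM_{i+1}$ is an integer not exceeding $10$. Equality holds exactly when the three ones are consecutive, the three minus ones are consecutive, and the two runs do not touch. So the maximizing vertices form the set $\mathcal V$ of cyclic shifts of
$$\pm(0,1,1,1,0,0,-1,-1,-1).$$
Their zero sets are the translates of $\{-4,0,4\}$.

Any $M$ in the cube can be moved to the section by a change of $\ell_1$ norm $\|t\|_1$. By (4), there are absolute rational constants $c_1,c_2>0$ such that
$$G(M)\le10-c_1\mathrm{dist}(M,\mathcal V)^2+c_2\|t\|$$
on the whole cube. Take $\mathcal T=\{v\otimes\mathbf 1:v\in\mathcal V\}$ and the translation-invariant form
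$$\frac q{c_1}\big(G(M)-\beta\|t\|^2\big)-\|x-M\otimes\mathbf 1\|^2,\qquad \beta=\frac{qc_2^2}{4c_1\delta}.$$
Since $\mathrm{dist}(x,\mathcal T)^2=q\,\mathrm{dist}(M,\mathcal V)^2+\|x-M\otimes\mathbf 1\|^2$, this form satisfies (2) with $W=10q/c_1$. ∎

*Proof of Theorem 1.* Start from Lemma 2 and apply Lemma 3 twice, using the masks of Lemma 4. The gap falls from $1/4$ to $1/8$. Since $\mathbb G$ is cyclic, the matrices $f_j[\mathbb G]$ are circulant. ∎

## III. PSPACE-Hardness of Checking Absolute Stability

We now prove the main result. From here on, $e_1$ denotes the first coordinate vector.

**Theorem 5.** *Given a rational matrix $A$, and with $b=c=e_1$, it is PSPACE-hard to distinguish between the following cases:*

1. *System (1) is absolutely stable in $[0,k]$ for every $k$.*
2. *For some periodic gain with values in $\{0,1\}$, system (1) has an exponentially growing solution.*

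*In particular, ABSOLUTE-STABILITY is PSPACE-hard.*

Call a quantity *moderate* if it is at most $2^{\pi(\ell)}$, where $\pi$ is a fixed polynomial and $\ell$ is the length of the input. Constants in $O(\cdot)$ are moderate and do not depend on parameters that have yet to be chosen.

If $F$ is a rational Hurwitz matrix of polynomial bit size, then the solution of $F^TP+PF=-I$ also has polynomial bit size. Hence
$$\|e^{Ft}\|\le C_0e^{-t/C_0} \tag{5}$$
for a moderate $C_0$. We write $z_s$ for the solution of $\dot z=Fz+gs$ with $z(0)=0$.

**Lemma 6.** *From an instance of Theorem 1 with $p\times p$ matrices, one can compute in polynomial time a rational Hurwitz matrix $F$, a vector $g\ne0$, a symmetric matrix $Q$ and a number $\theta>0$ with the following properties.*

*If the instance is negative, then for all $T$ and all measurable scalar inputs with $|s|\le1$,*
$$\int_0^Tz_s^TQz_s\,dt\le(\theta-1)T+O(1).$$
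*If it is positive, there is an input with values $\pm1$, constant between consecutive multiples of $2\pi/p$, such that for all $T$,*
$$\int_0^Tz_s^TQz_s\,dt\ge(\theta+1)T-O(1).$$

*Proof.* **1.** Multiply the matrices by $32$ and put $\theta=32\theta_0-2$. The two cases now have payoff at least $\theta+2$ and at most $\theta-2$. Write $C_j=(f_j(a-b))_{a,b\in Z_p}$ and
$$\gamma_{j,\nu}=p\sum_af_j(a)\cos(2\pi\nu a/p).$$
Let $\Gamma$ be a polynomially bounded positive integer with $|\gamma_{j,\nu}|\le\Gamma$.

For a real $2\pi$-periodic function $\psi$ with Fourier coefficients $\hat\psi(\nu)$, let $\vec\psi(\phi)=(\psi(\phi+2\pi a/p))_{a\in Z_p}$. Parseval's identity gives
$$\frac1{2\pi}\int_0^{2\pi}\vec\psi(\phi)^TC_j\vec\psi(\phi)\,d\phi=\sum_{\nu}\gamma_{j,\nu}|\hat\psi(\nu)|^2. \tag{6}$$

Put $N=(4J\Gamma p^2)^2$ and $w_\nu=\max(0,1-|\nu|/N)$. The Fejér kernel $K_N(\phi)=\sum w_\nu e^{\mathrm i\nu\phi}$ is nonnegative and has mean one. Let $R$ be the least even integer above $1000(J^2N\Gamma+\theta)$, and let $\alpha_j=R^{-2(J-j)-1}$. The filter bank is
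$$\dot z_{j,\nu}=(\mathrm i\nu-\alpha_j)z_{j,\nu}+\alpha_jz_{j+1,\nu}\quad(1\le j\le J,\ |\nu|<N),\qquad z_{J+1,\nu}=w_\nu s .$$
Since $z_{j,-\nu}=\bar z_{j,\nu}$, real and imaginary parts give a rational system $\dot z=Fz+gs$ of polynomial size. Its eigenvalues are $\mathrm i\nu-\alpha_j$, so $F$ is Hurwitz.

The variables $u_{j,\nu}=e^{-\mathrm i\nu t}z_{j,\nu}$ satisfy
$$\dot u_{j,\nu}=\alpha_j(u_{j+1,\nu}-u_{j,\nu}), \tag{7}$$
so they have modulus at most one. Let $z^TQz$ be the form $\sum\gamma_{j,\nu}|z_{j,\nu}|^2$ with each coefficient rounded to a rational within $1/(8JN)$. Rounding changes the value by at most $1/4$.

**2.** Suppose the instance is negative. At a cost of $O(1)$, we may assume that $T$ is a multiple of $2\pi$. By (5), at the same cost we may extend $s$ periodically and replace $z_s$ by the $T$-periodic solution.

Let $\psi_j(t,\phi)=\sum_\nu u_{j,\nu}(t)e^{\mathrm i\nu\phi}$. Then $\psi_{J+1}(t,\phi)=s(t)K_N(\phi-t)$, and by (7),
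$$\psi_j(t,\phi)=\int_0^\infty\alpha_je^{-\alpha_jt'}\psi_{j+1}(t-t',\phi)\,dt'. \tag{8}$$
Splitting the integral into intervals of length $2\pi$ gives
$$|\psi_J|\le\frac{2\pi\alpha_J}{1-e^{-2\pi\alpha_J}}\le1+\frac{2\pi}R .$$
By (8), the same bound holds for all $j\le J$.

Let $t_1$ be uniform on $[0,T]$. Obtain $t_{j+1}$ from $t_j$ by subtracting an independent exponential variable of rate $\alpha_j$. Every $t_j$ is uniform modulo $T$. For each fixed $\phi$, equation (8) says that the vectors
$$X_j=\vec\psi_j(t_j,\phi)/(1+2\pi/R),\qquad j=1,\dots,J,$$
form a martingale in the cube. Its payoff is at most $\theta-2$. Averaging over $\phi$ and using (6), we find that the mean of $z^TQz$ is at most
$$(1+2\pi/R)^2(\theta-2)+1/4\le\theta-1 .$$

**3.** Suppose a coin martingale $X$ has payoff at least $\theta+2$. Regard a vector in $[-1,1]^p$ as a $2\pi$-periodic step function with $p$ equal steps. For the function $X_j$, the left side of (6) is $X_j^TC_jX_j$, because $C_j$ is circulant. Also $|\hat X_j(\nu)|\le p/(\pi|\nu|)$ and $1-w_\nu^2\le\sqrt{2|\nu|/N}$. Hence
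$$E\sum_{j,\nu}\gamma_{j,\nu}w_\nu^2|\hat X_j(\nu)|^2\ge\theta+2-\frac{J\Gamma p^2}{\sqrt N}=\theta+\frac74. \tag{9}$$

Let $\ell_j=2\pi R^{2(J-j)+2}$ for $j\le J+1$. Replace the coins by the square waves $\epsilon_j(t)=(-1)^{\lfloor t/\ell_j\rfloor}$. Over the period $\ell_1$, these are independent and fair. This turns $X_j$ into a function $X_j^t$ of time, constant between multiples of $\ell_j$. Let $s(t)$ be the value of the step function $X_J^t$ at the point $t$, and put
$$\mu_{j,\nu}(t)=w_\nu\hat X^t_j(\nu)\quad(j\le J),\qquad \mu_{J+1,\nu}(t)=w_\nu s(t)e^{-\mathrm i\nu t}.$$

We compare $u_{j,\nu}$ with $\mu_{j,\nu}$. The difference $\mu_{j+1,\nu}-\mu_{j,\nu}$ is bounded by $2$ and has mean zero between consecutive multiples of $2\ell_{j+1}$. Integration by parts shows that the $j$th filter in (7) maps it to a function bounded by $8\alpha_j\ell_{j+1}=16\pi/R$.

Next, $\mu_{j,\nu}$ has at most $1+T/\ell_j$ jumps in $[0,T]$, counting the one at time zero. The $j$th filter reproduces it with an $L^1$ error of at most $2/\alpha_j$ per jump. Each filter is a contraction on $L^1[0,T]$, so downward induction on $j$ gives
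$$\int_0^T|u_{j,\nu}-\mu_{j,\nu}|\,dt\le J\Big(\frac{51T}R+\frac2{\alpha_1}\Big).$$
By the choice of $R$, the integrals of $\sum\gamma_{j,\nu}|u_{j,\nu}|^2$ and $\sum\gamma_{j,\nu}|\mu_{j,\nu}|^2$ differ by at most $T/4+O(1)$. The second integrand has moderate period, and its mean is the left side of (9). Allowing $1/4$ for rounding completes the proof. ∎

We now connect the filter bank to an oscillator with a variable damper. Solve $F^TP+PF=-Q$ and put $h=2Pg$. With state $y=(v,x,z)$, consider
$$\begin{aligned}\dot v&=-\omega x-\eta\theta v-\kappa(t)v,\\ \dot x&=\omega v-\eta\theta x+\eta h^Tz,\\ \dot z&=Fz+gx.\end{aligned} \tag{10}$$
This is (1) with $b=c=e_1$. Let $\Phi_\kappa(t,t')$ be its transition matrix, and let $\rho$ denote the spectral radius. Put
$$r=\sqrt{x^2+v^2},\qquad M=8C_0^2\|g\|,\qquad |y|_*=\max(r,\|z\|/M).$$

**Lemma 7.** *One can compute moderate integers $T,\omega,k$ such that the following hold with $\eta=T^{-2}$.*

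*(a) For every bounded gain $\kappa\ge0$ and $0\le t-t'\le2T$, we have $\|\Phi_\kappa(t,t')\|=O(1)$.*

*(b) If the instance is negative, then $|\Phi_\kappa(T,0)|_*\le1-1/(2T)$ for every bounded gain $\kappa\ge0$.*

*(c) If it is positive, then for each $\kappa_0\in\{0,1\}$ there are a time $T_1\in[T,2T]$ and a gain with values in $\{\kappa_0,k\}$ and at most $2pT$ switches such that $\rho(\Phi_\kappa(T_1,0))\ge1+1/(4T)$.*

*Proof.* We choose $T$, then $\omega$, then $k$. The implied constants depend on none of them, nor on $\kappa$.

**1.** Let $|y(0)|_*\le1$. As long as $r\le2$, inequality (5) gives
$$\|z(t)\|\le C_0Me^{-t/C_0}+M/4.$$
From (10),
$$\tfrac12\tfrac d{dt}r^2=\eta\,(xh^Tz-\theta r^2)-\kappa v^2\le O(\eta). \tag{11}$$
So for large $T$ we have $r\le2$ throughout $[0,T]$, $\|z(T)\|\le M/2$, and
$$r(t)^2\le r(t')^2+O(1/T)\quad\text{for }0\le t'\le t\le T. \tag{12}$$
Applying these bounds on two consecutive intervals proves (a).

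Since $\frac d{dt}z^TPz=xh^Tz-z^TQz$ and $z=z_x+e^{Ft}z(0)$, we also have
$$\int_0^Txh^Tz\,dt=\int_0^Tz_x^TQz_x\,dt+O(1). \tag{13}$$
This holds for any input with $|x|\le2$ and any initial state with $\|z(0)\|\le M$.

**2.** Suppose the instance is negative. By (12), $x^2\le1+O(1/T)$. Lemma 6 and (13) then give $\int_0^Txh^Tz\,dt\le(\theta-1)T+O(1)$. By (12) again, $\int_0^Tr^2dt\ge Tr(T)^2-O(1)$. Integrating (11) yields
$$\Big(1+\frac{2\theta}T\Big)r(T)^2\le1+\frac{2\theta}T-\frac2T+O(T^{-2}).$$
For large $T$ this gives $r(T)^2\le1-1/T$. Together with $\|z(T)\|\le M/2$, it proves (b).

**3.** Suppose the instance is positive, and take the input $s$ of Lemma 6. At a cost of $O(1)$, alter $s$ near $0$ and $T$ so that it equals $1$ at both ends and each interval of constancy has length at least $1/p$.

Consider the *ideal system*
$$\dot x=\eta(h^Tz-\theta x),\qquad\dot z=Fz+gx, \tag{14}$$
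in which $x$ is replaced by $-x$ at each jump of $s$. As in Step 1, its transition matrices within $[0,T]$ are $O(1)$. Let $\Psi$ be its transition matrix over $[0,T]$.

Start from $x(0)=1$ and $\|z(0)\|\le M$. The function $\tilde r=sx$ is continuous and has derivative $\eta(sh^Tz-\theta\tilde r)$. Hence $\tilde r=1+O(1/T)$ and $z=z_s+e^{Ft}z(0)+O(1/T)$. By (13) with input $s$, for large $T$,
$$x(T)=1+\eta\Big(\int_0^Tz_s^TQz_s\,dt-\theta T+O(1)\Big)\ge1+\frac1{2T}.$$
Also $\|z(T)\|\le M/2$. Thus $\Psi$ preserves the cone $\|z\|\le Mx$, and on this cone it multiplies $x$ by at least $1+1/(2T)$. Therefore $\rho(\Psi)\ge1+1/(2T)$. We now fix $T$.

**4.** We imitate the ideal system in (10). For each interval on which $s$ is constant, apply $\kappa=k$ for the same length of time. For each jump of $s$, apply $\kappa=\kappa_0$ for time $\pi/\omega$. The total time $T_1$ lies in $[T,2T]$ once $\omega\ge\pi p$.

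During a jump, the system matrix is $\omega$ times the generator of rotations in the $(v,x)$ plane, plus a matrix of norm $O(1)$. So the transition matrix of a jump is $\mathrm{diag}(-1,-1,I)+O(1/\omega)$.

While $\kappa=k$, a solution starting from a unit vector satisfies $|v(t)|\le e^{-kt}+O(\omega/k)$, by (a). The term $\omega v$ in the second equation of (10) therefore has $L^1$ norm $O(\omega^2T/k)$. If $A_0$ is the matrix of (14), the transition matrix over a time $t\in[1/p,T]$ is
$$\mathrm{diag}(0,e^{A_0t})+O(\omega^2T/k).$$

There are at most $pT$ factors of each kind, and the partial products of both systems are $O(1)$. Replacing the factors one at a time gives
$$\Phi_\kappa(T_1,0)=\mathrm{diag}(0,\Psi)+O(T/\omega+\omega^2T^2/k).$$
Elsner's inequality [6] implies that any two $n\times n$ matrices satisfy
$$|\rho(B)-\rho(B')|\le(\|B\|+\|B'\|)^{1-1/n}\|B-B'\|^{1/n}. \tag{15}$$
Here $n$ is polynomially bounded, so the $n$th power of a moderate number is moderate. A moderate $\omega$, followed by a moderate $k$, thus makes the two spectral radii differ by at most $1/(4T)$. This proves (c). ∎

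*Proof of Theorem 5.* Combine Theorem 1 with Lemmas 6 and 7. In the negative case, (a) and (b) give exponential decay, uniformly over all bounded gains $\kappa\ge0$. In the positive case, repeat the gain from (c) with $\kappa_0=0$ periodically. This produces an exponentially growing solution. Finally, divide the matrix of (10) by $k$. This rescales time and turns the gains $\{0,k\}$ into $\{0,1\}$. ∎

**Remark.** The largest stable sector is infinite in the first case of Theorem 5 and has length at most $1$ in the second. Unless P = PSPACE, no polynomial-time algorithm approximates it within any factor.

## IV. Complexity of Approximating Stability Margins

Let $A_c$ and $\Delta$ be $n\times n$ matrices, with $\Delta$ entrywise nonnegative. Their *switching radius* is the supremum of those $r\ge0$ for which $\dot y=A(t)y$ is uniformly exponentially stable over all measurable $A(t)$ with $|A(t)-A_c|\le r\Delta$ entrywise. We set it to zero if there is no such $r$.

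**Theorem 8.** *For each fixed $\varepsilon\in(0,1)$, it is PSPACE-hard to distinguish switching radius at least $1$ from switching radius less than $n^{\varepsilon-1}$.*

*Proof.* **1.** Let $A$ be the matrix of (10) at $\kappa=0$, and let $n_0$ be its order. Put
$$L=(n_0+\lceil\log_2k\rceil)^{\lceil2/\varepsilon\rceil}.$$
We replace the gain by a fast cascade:
$$\dot y=Ay-e_1\xi_L,\qquad \tau\dot\xi_j=-\xi_j+d_j(t)\xi_{j-1}\quad(1\le j\le L),\qquad\xi_0=v. \tag{16}$$
Each $d_j$ occupies one matrix entry, so the condit                                       ions $|d_j-1|\le r$ define an interval matrix of order $n=n_0+L$. Implied constants may now depend on $T,\omega,k,L$, but not on $\tau$.

**2.** Let $0\le d_j(t)\le2$. Define $\pi_0=1$ and
$$\tau\dot\pi_j=-\pi_j+d_j\pi_{j-1},\qquad\pi_j(0)=0.$$
Then $0\le\pi_j\le2^j$. The errors $\zeta_j=\xi_j-\pi_jv$ satisfy $\zeta_0=0$ and
$$\dot y=(A-\pi_Le_1e_1^T)y-e_1\zeta_L,\qquad\tau\dot\zeta_j=-\zeta_j+d_j\zeta_{j-1}-\tau\pi_j\dot v .$$
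In the norm $\max_j4^{-j}|\zeta_j|$, the unforced cascade contracts at rate $1/(2\tau)$.

Start from a unit vector, and let $S$ be the maximum of $\|y\|+\|\zeta\|$ on $[0,2T]$. Then $\dot v=O(S)$, so $\zeta(t)=O(e^{-t/(2\tau)}+\tau S)$. By Lemma 7(a),
$$y(t)=\Phi_{\pi_L}(t,0)y(0)+O(\tau+\tau S).$$
It follows that $S=O(1)$ when $\tau$ is small. For $T\le t\le2T$, the transition matrix of (16) is therefore
$$\begin{pmatrix}\Phi_{\pi_L}(t,0)&0\\ \pi(t)e_1^T\Phi_{\pi_L}(t,0)&0\end{pmatrix}+O(\tau), \tag{17}$$
where $\pi=(\pi_1,\dots,\pi_L)^T$.

**3.** In the negative case, take $t=T$ and use the norm $\max(|y|_*,2^{-L}\|\xi\|_\infty)$. By Lemma 7(b), the matrix (17) has norm at most $1-1/(2T)+O(\tau)$. This is less than one for a moderate value of $1/\tau$. So the radius is at least $1$.

In the positive case, take the gain $\kappa$ of Lemma 7(c) with $\kappa_0=1$, and let $d_j=\kappa^{1/L}$. Then
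$$0\le d_j-1\le\frac{\log_2k}L\le L^{\varepsilon/2-1}<n^{\varepsilon-1}.$$
From time zero and after each switch, $\pi_L$ approaches $\kappa$ at rate $1/(2\tau)$. Thus $\int_0^{T_1}|\pi_L-\kappa|\,dt=O(\tau)$, and Lemma 7(a) gives
$$\Phi_{\pi_L}(T_1,0)=\Phi_\kappa(T_1,0)+O(\tau).$$
By (15), a moderate value of $1/\tau$ makes the spectral radius of (17) at $t=T_1$ exceed one. Repeating the $d_j$ periodically destabilizes (16). ∎

We end with the upper bound. For matrices $A_1,\dots,A_K$, let
$$\lambda=\lim_{t\to\infty}\frac1t\log\sup\|\Phi(t,0)\|,$$
where the supremum is over all measurable $A(t)$ in their convex hull. The switching stability property of [8] is the condition $\lambda<0$.

**Theorem 9.** *Given rational $A_1,\dots,A_K$ and a rational $\varepsilon>0$ written in binary, distinguishing $\lambda\le-\varepsilon$ from $\lambda\ge0$ is PSPACE-complete. It remains so for two matrices that differ in one entry.*

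*Proof.* **1.** Hardness follows from Lemma 7. For the pair $\{A,A-ke_1e_1^T\}$, it gives $\lambda\le-1/(2T^2)$ in the negative case and $\lambda>0$ in the positive case.

**2.** For the upper bound, rescale time so that $\|A_i\|\le1$ and $\varepsilon\le1$. Let $\mathcal M$ be the closure of the set of transition matrices over unit time. Its joint spectral radius is $\hat\rho(\mathcal M)=e^\lambda$. Its elements and their inverses have norm at most $e$.

We use the uniform Hölder estimate of [3, Section 2], which answers a question of [5]. It states that if two compact sets of $n\times n$ matrices have norms at most $B$ and Hausdorff distance $\delta$, then their joint spectral radii differ by at most $n(2n+1)B^{1-1/n}\delta^{1/n}$.

Put $\delta=(\varepsilon/(40n^2))^n$, and let $\mathcal M_\delta$ be the closed $\delta$-neighborhood of $\mathcal M$. Taking $B=4$ shows that
$$\lambda\le-\varepsilon\quad\Longrightarrow\quad\hat\rho(\mathcal M_\delta)<1. \tag{18}$$

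**3.** A nondeterministic machine can run Euler's method on $[0,1]$ in polynomial space, using an exponentially small step and guessing the convex weights at each step. With polynomially many bits of precision, its possible outputs form a set $\tilde{\mathcal M}$ within Hausdorff distance $\delta/100$ of $\mathcal M$.

Take a dyadic grid with mesh between $\delta/(200n)$ and $\delta/(100n)$. Form a graph on the grid points with $1/2\le\|x\|\le2$. For each integer $w$ with $|w|\le2$, put an edge of weight $w$ from $x$ to $x'$ if
$$\|\tilde Mx-2^wx'\|\le\delta/4\quad\text{for some }\tilde M\in\tilde{\mathcal M}.$$
A rank-one correction of $\tilde M$ gives an element of $\mathcal M_\delta$ that maps $x$ exactly to $2^wx'$. So a cycle of nonnegative weight implies $\hat\rho(\mathcal M_\delta)\ge1$. By (18), there is no such cycle when $\lambda\le-\varepsilon$.

If $\lambda\ge0$, then for every length some product from $\mathcal M$ maps a unit vector to a vector of norm at least one. Scale the successive images by powers of two so that their norms lie in $[3/4,3/2)$, and round them to the grid. This gives arbitrarily long walks of nonnegative weight. Hence some simple cycle has nonnegative weight.

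Such a cycle can be guessed edge by edge in polynomial space. Savitch's theorem (see [4]) removes the nondeterminism. ∎

**Remark.** Adding $aI$ to every matrix adds $a$ to $\lambda$. Bisection therefore computes $\lambda$ to within $2^{-b}$ in space polynomial in $b$ and the length of the input.
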